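\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}}

\title[Nonradial stability for the Keller--Segel system]{Nonradial stability of self-similar blow-up for the Keller--Segel system in every supercritical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\ge3$, the parabolic-elliptic Keller--Segel system has an explicit backward self-similar solution, found by Brenner et al. We prove that it is stable for all $d\geq 3$, with no symmetry or spectral assumption, under perturbations of critical regularity. This was known for $d=3$ and $H^2$ perturbations (Li and Zhou). For $d\ge4$ only a conditional radial result was available (Collot and Zhang). We also show that every self-similar profile with quadratic decay is stable along an analytic manifold of finite codimension of nonradial data. For highly concentrated radial profiles in dimensions $4\le d\le 9$, this codimension is the same as in the radial class. In all cases the blow-up time and point are analytic in the data, and the solution is described pointwise up to the blow-up time. The main tool is a maximum principle for the nonlocal linearized operator on spherical harmonics of degree at least two.
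\end{abstract}

\maketitle

\section{Introduction}

\subsection{The parabolic-elliptic Keller--Segel system}

We study singular solutions of
\begin{equation}\label{KS}
\partial_tu=\Delta u-\nabla\cdot(u\nabla\Phi_u),\qquad \nabla\Phi_u=-\frac{x}{|\mathbb S^{d-1}||x|^d}*u,\qquad x\in\R^d,
\end{equation}
so that $-\Delta\Phi_u=u$. This is a basic model of chemotaxis and of self-gravitating particles. It conserves mass and is invariant under translations and under the scaling $u\mapsto\mu^2u(\mu^2t,\mu x)$. A blow-up at time $T$ is of type I if $(T-t)\|u(t)\|_{L^\infty}$ stays bounded, and of type II otherwise.

We call \emph{profile} any smooth function $U\not\equiv0$ with $|U(y)|\lesssim(1+|y|)^{-2}$ such that
\begin{equation}\label{ss}
u_*(t,x)=\frac1{1-t}U\Big(\frac x{\sqrt{1-t}}\Big)
\end{equation}
solves \eqref{KS}. Equivalently,
\begin{equation}\label{profile}
\Delta U-\tfrac12\Lambda U-\nabla\cdot(U\nabla\Phi_U)=0,\qquad\Lambda=2+y\cdot\nabla .
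\end{equation}

\subsection{The two-dimensional case}

For $d=2$ the mass is scale invariant, and $8\pi$ is the threshold for blow-up \cite{BDP}. The known stable singularity is of type II and concentrates a stationary state. Its stability was proved in \cite{RS} for radial data and in \cite{CGMN1} for general data.

\subsection{The higher dimensional case}

For $d\ge3$ several mechanisms coexist, among them collapsing rings \cite{CGMN2} and type I blow-up with a logarithmic correction \cite{NNZ}. Radial nonnegative type I singularities are asymptotically self-similar \cite{GMS}; see \cite{CS} for a sharp description in the radially decreasing case. Brenner et al.\ \cite{BCKSV} found the profile
\begin{equation}\label{U0}
U_0(y)=\frac{4(d-2)(2d+|y|^2)}{(2(d-2)+|y|^2)^2},\qquad d\geq 3,
\end{equation}
and conjectured from numerical evidence that it is radially stable. For $3\le d\le9$ there are infinitely many other radial profiles, obtained by shooting \cite{HMV,BCKSV} or by matched asymptotics \cite{NWZ}.

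Glogi\'c and Sch\"orkhuber \cite{GS} proved the radial stability of $U_0$ for $d=3$. Collot and Zhang \cite{CZ}, whose paper is our starting point, treated bounded radial perturbations. They showed that $U_0$ is stable for $d=3$, and for $d\ge4$ \emph{provided} the number $N_0$ of its radial non-decaying modes equals $1$. They also showed that the other radial profiles are stable along Lipschitz manifolds of radial data of finite codimension.

The nonradial results that we know of are all three-dimensional. Li and Zhou proved the finite codimensional stability of $U_0$ in \cite{LZ1}. They proved its full stability in $H^2(\R^3)$ in \cite{LZ2}, using a computer evaluation of two integrals. Li, Sun and Zhang \cite{LSZ} treated the profiles of \cite{NWZ} of large index. They proved that translations are the only nonradial unstable modes, and built a Lipschitz stable manifold in a subspace of $H^2(\R^3)$. Both \cite{GS} and \cite{LZ2} anticipate extensions to higher dimensions, without carrying them out.

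\subsection{Main results}

Throughout the paper we fix
\[
d\ge3,\qquad \frac d2<p<d,\qquad\beta=1-\frac d{2p}\in\Big(0,\frac12\Big).
\]
Perturbations are measured in the Besov space $\cB=B^{-2\beta}_{p,\infty}(\R^d)$, with norm
\[
\|v\|_{\cB}=\sup_{0<t\le1}t^\beta\|e^{t\Delta}v\|_{L^p}.
\]
Its regularity is critical for the scaling. It contains $L^q$ for $d/2\le q\le p$, as well as weak $L^{d/2}$. Solutions are mild solutions, see Section \ref{notations}.

\begin{theorem}[Stability of $U_0$ in all dimensions]\label{th1}
Let $d\ge3$ and $U=U_0$. There exist $\epsilon,\omega,C>0$ such that, if $\|v_0\|_\cB\le\epsilon$, the solution of \eqref{KS} with data $u_0=U+v_0$ blows up at a finite time $T$ and at a single point $x_*$. Writing
\[
u(t,x)=\frac1{T-t}U\Big(\frac{x-x_*}{\sqrt{T-t}}\Big)+\tilde u(t,x),
\]
the following properties hold.

\noindent{\rm(i)} \emph{Decay of the remainder.} For $T-\frac1{16}\le t<T$ and $x\in\R^d$,
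\[
|\tilde u(t,x)|\le C\|v_0\|_\cB\Big(1+\big(T-t+|x-x_*|^2\big)^{\omega-1}\Big),\qquad
\|\tilde u(t)\|_{L^p}\le C\|v_0\|_\cB(T-t)^{\omega-\beta}.
\]
Hence the blow-up is of type I, and the rescaled solution tends to $U$ in $L^p\cap L^\infty$.

\noindent{\rm(ii)} \emph{Limit at the blow-up time.} As $t\to T$, $u(t)$ converges to a function $u^*$, uniformly outside every neighbourhood of $x_*$. If $u_0\in L^q\cap L^\infty$ with $1\le q<d/2$, it also converges in $L^q(\R^d)$.

\noindent{\rm(iii)} \emph{Dependence on the data.} $T$ and $x_*$ are real analytic functions of $v_0\in\cB$, equal to $1$ and $0$ at $v_0=0$.
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item We also prove that $N_0=1$ for every $d\ge3$ (Proposition \ref{modeU0}). So \cite[Theorem 1.1]{CZ}, which allows radial bounded perturbations with no decay, is now unconditional. Without symmetry, $\nabla\Phi_u$ is not defined for general bounded $u$.
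\item By (i), $u^*(x)=4(d-2)|x-x_*|^{-2}\big(1+O(|x-x_*|^{2\omega})\big)$ near $x_*$. As observed in \cite{CS}, the earlier stability theorems do not by themselves give the final profile.
\item The set of data in $L^p$ whose rescaled solution tends to $U_0$ in $L^p$ is open. This follows from continuous dependence and the theorem, applied at a late time after rescaling. The set contains smooth truncations of $U_0$ and hence, by scaling, nonnegative $C_c^\infty$ data of every positive mass.
\end{itemize}
\end{remark}

For a general profile $U$, the linearized operator is
\begin{equation}\label{L}
\cL f=\Delta f-\tfrac12\Lambda f-\nabla\cdot(f\nabla\Phi_U+U\nabla\Phi_f).
\end{equation}
Let $X_u\subset L^p$ be the sum of its generalized eigenspaces for eigenvalues with $\re\lambda\ge0$. By Proposition \ref{semigroup}, $N=\dim X_u$ is finite, and $X_u$ contains the $d+1$ modes $\Lambda U,\partial_1U,\dots,\partial_dU$ generated by the symmetries.

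\begin{theorem}[Analytic finite codimensional stability of all profiles]\label{th2}
Let $d\ge3$ and let $U$ be any profile, radial or not. For $1\le j\le N-d-1$ there exist $\varphi_j\in C_c^\infty(\R^d)$ and real analytic functions $c_j$, defined near $0$ in $\cB$ and vanishing at $0$, such that all the conclusions of Theorem \ref{th1} hold for the data
\[
u_0=U+v_0+\sum_{j=1}^{N-d-1}c_j(v_0)\varphi_j .
\]
Near $U$, these data form an analytic submanifold of $\cB$ of codimension $N-d-1$.
\end{theorem}

\begin{theorem}[Codimension for concentrated profiles]\label{th3}
Let $4\le d\le9$ and $M>0$. There exists $A>0$ with the following property. Let $U$ be a radial profile with $U(0)\ge A$, which is either radially nonincreasing or satisfies $|y|^2|U(y)|\le M$ for $|y|\ge1$. Then
\[
X_u=X_u^{\rm rad}\oplus\Span(\partial_1U,\dots,\partial_dU),
\]
where $X_u^{\rm rad}$ consists of the radial elements of $X_u$. So the codimension in Theorem \ref{th2} is $\dim X_u^{\rm rad}-1$, as in the radial class.
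\end{theorem}

\begin{remark}
The profiles of \cite{NWZ} concentrate at the origin and approach $2(d-2)|y|^{-2}$ away from it, so Theorem \ref{th3} covers all but finitely many of them. For that family, the case $d=3$ is the result of \cite{LSZ}, which we do not reprove. We do not determine $N$ for the excited profiles of low index.
\end{remark}

\subsection{Novelties}

Theorems \ref{th1} and \ref{th2} remove the radial symmetry from both theorems of \cite{CZ}, and the spectral hypothesis from the first. They also replace Lipschitz dependence by analytic dependence.

The main difficulty is that $\cL$ is nonlocal and not self-adjoint, and that there is little room in high dimensions. On spherical harmonics of degree two, the linearization at $U_0$ has an approximate zero mode with error $O(d^{-2})$ (Remark \ref{margin}). The works \cite{LZ2,LSZ} treat degrees $\ell\ge2$ by estimating quadratic forms. We instead conjugate $\cL$ exactly to a diffusion operator plus two integral operators whose kernels have fixed signs. A maximum principle then reduces the exclusion of all complex unstable eigenvalues to finding one positive supersolution. The constant $1$ is a supersolution in all our cases except $(d,\ell)=(3,2)$, where an explicit power works. No numerical computation is used.

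Several ingredients come from earlier work. A partial mass adapted to spherical harmonics appears in \cite{LZ2}. In degree $0$ we remove the known eigenfunction by the supersymmetric method, as in \cite{GS}. In degree $1$ the same operation plays the role of the wave operator of \cite{LZ2,LSZ}, an idea that goes back to \cite{LWZ}. The nonlinear analysis combines Kato's solution spaces \cite{Kato}, the parameter trick for analyticity \cite{Ang}, and the Perron--Irwin construction of stable manifolds \cite{Irwin}.

\subsection*{Organization of the paper}
Section \ref{s2} introduces the partial mass of a spherical harmonic component. Section \ref{s3} contains the spectral analysis and the proof of Theorem \ref{th3}. Theorems \ref{th1} and \ref{th2} are proved together in Section \ref{s4}. Two parabolic estimates are proved in the Appendix.

\section{Notations}\label{s2}

\subsection{The partial mass framework for spherical harmonics}

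Radial functions are written as functions of $z=|y|^2/2$, and a prime denotes $d/dz$. For $m>0$ the operators
\[
D_mg=2zg'+mg,\qquad I_mF(z)=\frac12\int_0^1\sigma^{\frac m2-1}F(\sigma z)\,d\sigma
\]
are mutually inverse on $C^\infty([0,\infty))$, and $D_m(ab)=aD_mb+2za'b$. If $H$ is a homogeneous harmonic polynomial of degree $\ell$, then
\[
\Delta(FH)=(D_mF')H,\qquad y\cdot\nabla(FH)=(2zF'+\ell F)H,\qquad\text{where } m=d+2\ell .
\]
From now on $m$ has this value.

For a radial profile $U$ we set
\[
w=I_dU,\qquad\gamma=-w'.
\]
Then $\nabla\Phi_U=-wy$, $U=2zw'+dw$ and $U'=-D_{d+2}\gamma$. The function $w$ is twice the reduced mass of \cite{GS,CZ}. Applying $I_d$ to \eqref{profile} gives $U'+wU=zw'+w$. This identity and its derivative read
\begin{align}
&2zw''+(d+2-z+2zw)w'+dw^2-w=0,\label{eqw}\\
&2z\gamma''+(d+4-z+2zw)\gamma'+\big(U+(d+2)w-2\big)\gamma=0.\label{eqgamma}
\end{align}

\begin{lemma}\label{intertwine}
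Let $f=FH$ with $F\in C^\infty([0,\infty))$, and let $g=I_mF$. Assume that $\nabla\Phi_f=\nabla(GH)$, where $G'=-g$. Then $\cL f=(D_mB_\ell g)H$, with
\[
B_\ell g=2zg''+(m+2-z+2zw)g'+\Big(U+(d+\ell)w-1-\frac\ell2\Big)g+\ell\gamma G-2\ell(\ell-1)I_m(\gamma G).
\]
\end{lemma}

\begin{proof}
By \eqref{L}, $\cL f$ is the product of $H$ and
\begin{equation}\label{radialfactor}
D_mF'-zF'-\Big(1+\frac\ell2\Big)F+\Big[w(2zF'+\ell F)+2UF+2zU'g-\ell U'G\Big].
\end{equation}
Since $F=2zg'+mg$, we have
\[
B_\ell g=F'-zg'-\Big(1+\frac\ell2\Big)g+\Big[wF+Ug-\ell wg+\ell\gamma G-2\ell(\ell-1)I_m(\gamma G)\Big].
\]
The operator $D_m$ commutes with $z\partial_z$, so it maps the first three terms to those of \eqref{radialfactor}. It maps one bracket to the other because
\begin{align*}
D_m(wF)&=w(2zF'+2\ell F)+UF,& D_m(Ug)&=UF+2zU'g,\\
D_m(wg)&=wF-2z\gamma g,& D_m(\gamma G)&=\big(2(\ell-1)\gamma-U'\big)G-2z\gamma g.\qedhere
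\end{align*}
\end{proof}

We call a radial profile \emph{admissible} if, on $[0,\infty)$,
\begin{equation}\label{adm}
U'<0,\qquad\gamma\gtrsim(1+z)^{-2},\qquad|\gamma'|\lesssim(1+z)^{-3}.
\end{equation}
The bounds $|w|\lesssim(1+z)^{-1}$ and $|\gamma|\lesssim(1+z)^{-2}$ hold for every radial profile. For an admissible profile we set
\[
J=-\frac{\gamma'}\gamma-w,\qquad b_\ell=m+2-z-2zw-4zJ,\qquad V_\ell=1-\frac\ell2-\ell w-2(\ell-1)J .
\]
Note that $J=O(1/z)$ at infinity. Substituting $g=\gamma h$ and using \eqref{eqgamma}, we obtain $B_\ell(\gamma h)=\gamma M_\ell h$, where
\begin{equation}\label{M}
M_\ell h=2zh''+b_\ell h'+V_\ell h+\ell G-\frac{2\ell(\ell-1)}\gamma I_m(\gamma G),\qquad G'=-\gamma h .
\end{equation}

\subsection{Notations and mild solutions}\label{notations}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^d)$. Implicit constants may depend on $d$, $p$ and the profile. Let $1/p^*=1/p-1/d$. The Hardy--Littlewood--Sobolev inequality gives $\|\nabla\Phi_g\|_{p^*}\lesssim\|g\|_p$. Since $1/p+1/p^*<1$, it follows that
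\begin{equation}\label{bilinear}
\|e^{t\Delta}\nabla\cdot(f\nabla\Phi_g)\|_p\lesssim t^{\beta-1}\|f\|_p\|\nabla\Phi_g\|_{p^*}\lesssim t^{\beta-1}\|f\|_p\|g\|_p .
\end{equation}
A solution of \eqref{KS} is a function $u\in C((0,T);L^p)$ that satisfies Duhamel's formula and for which $\limsup_{t\to0}t^\beta\|u(t)\|_p$ is below a small fixed constant. By \eqref{bilinear} and the usual contraction argument \cite{Kato}, such a solution is unique. It is smooth for $t>0$. For $u_0\in L^p$ it is the usual solution in $C([0,T);L^p)$.

For any profile we have $|\nabla\Phi_U|\lesssim(1+|y|)^{-1}$. So $u_*$ and $\nabla\Phi_{u_*}$ are bounded on $\{|x|\ge\frac12\}$, uniformly for $t<1$. Interior parabolic estimates then bound $\nabla u_*$ on $\{|x|=1\}$, which means that $|\nabla U|\lesssim(1+|y|)^{-3}$. In particular $U$, $\Lambda U$ and $\nabla U$ belong to $L^p\cap L^\infty$.

\section{Eigenfunctions and spectral gap}\label{s3}

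\subsection{The linearized semigroup}

Linearize \eqref{KS} at $u_*$ and pass to the variables $s=-\log(1-t)$, $y=x/\sqrt{1-t}$. By \eqref{bilinear} this defines a strongly continuous semigroup on $L^p$, which solves
\begin{equation}\label{duhamel}
S(s)=S_0(s)-\int_0^sK(s-\sigma)S(\sigma)\,d\sigma .
\end{equation}
Here
\[
S_0(s)f=e^{-s}\big(e^{(1-e^{-s})\Delta}f\big)(e^{-s/2}\,\cdot),\qquad K(s)f=S_0(s)\nabla\cdot(f\nabla\Phi_U+U\nabla\Phi_f).
\]
The generator of $S$ acts as $\cL$ in the sense of distributions.

\begin{proposition}\label{semigroup}
For any profile, $X_u$ is finite dimensional and consists of smooth bounded functions. It has a closed invariant complement $X_s$ on which $\|S(s)\|\lesssim e^{-2\omega s}$, for some $\omega\in(0,\frac12)$. The functions $\Lambda U$ and $\partial_jU$ are linearly independent eigenfunctions, with eigenvalues $1$ and $\frac12$ respectively.
\end{proposition}

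\begin{proof}
We have $\|S_0(s)\|\le e^{-\beta s}$, and $\|K(s)\|\lesssim s^{\beta-1}$ for $s\le1$. Each $K(s)$ is compact. Indeed, by \eqref{bilinear}, truncating $\nabla\Phi_U$ in $L^{p^*}$ and $U$ in $L^p$ changes it by an operator of small norm, and the truncated operator is compact by the Kolmogorov--Riesz criterion. Since $K(s)=S_0(s-s')K(s')$, the map $K$ is norm continuous on $(0,\infty)$. The integral in \eqref{duhamel} is thus a norm limit of compact operators.

Therefore $S(1)$ is at distance less than $1$ from a compact operator, that is, the semigroup is quasi-compact. By \cite[Theorem V.3.7]{EN}, the spectrum of the generator in $\{\re\lambda\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace.

Since $X_u=S(1)X_u$, its elements are bounded by Lemma \ref{smoothing}. They are smooth by local elliptic regularity, applied along each Jordan chain. The eigenfunctions $\Lambda U$ and $\partial_jU$ are obtained by differentiating the translates of $u_*$ in time and space. They are independent because $U$ is smooth, nonzero and tends to $0$ at infinity.
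\end{proof}

\subsection{Two criteria for mode stability}

Let $U$ be an admissible radial profile. In the rest of this section functions are complex valued.

Let $H$ be a real homogeneous harmonic polynomial of degree $\ell$, normalized in $L^2(\mathbb S^{d-1})$. Let $P_H$ be the operator that projects onto $H$ on each sphere centred at the origin. By Schur's orthogonality relations, $P_H$ is a weighted average of rotations, so it commutes with $S(s)$. Hence $X_H=P_HX_u$ is an $\cL$-invariant subspace of $X_u$. As spherical harmonics are complete, it suffices to determine each $X_H$.

Let $f\in X_H$. Since $f$ is smooth, $f=FH$ with $F\in C^\infty([0,\infty))$. Its partial mass $g=I_mF$ satisfies $g(r^2/2)=r^{-m}\int_{|y|<r}fH$. By H\"older's inequality,
\begin{equation}\label{decayg}
|g(z)|\lesssim z^{\beta-1-\ell/2}.
\end{equation}
Set $G=\int_z^\infty g$ if $\ell\ge1$, and $G=-\int_0^zg$ if $\ell=0$. Then $-\Delta(GH)=f$, and $\nabla(GH)=O(|y|^{2\beta-1})$ tends to $0$ at infinity. The field $\nabla(GH)-\nabla\Phi_f$ is harmonic and $\nabla\Phi_f\in L^{p^*}$, so the field vanishes by the mean value property. Lemma \ref{intertwine} therefore applies, and \emph{the injective map $f\mapsto h=g/\gamma$ conjugates $\cL$ on $X_H$ to $M_\ell$}.

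Suppose first that $\ell=1$, or that $\ell=0$ and $J\equiv0$. Then $V_\ell'h+\ell G'=0$. Differentiating \eqref{M} gives a local operator:
\begin{equation}\label{K}
(M_\ell h)'=\mathcal K_\ell h',\qquad\mathcal K_\ell\kappa=(2z\kappa'+b_\ell\kappa)'+V_\ell\kappa .
\end{equation}
Define a weight $\rho>0$ by $2z\rho'=b_\ell\rho$. It behaves like $z^{m/2+1}$ at $0$ and decays exponentially at infinity.

\begin{lemma}[Low degrees]\label{low}
Let $\ell=1$, or $\ell=0$ and $J\equiv0$. Assume that some real $\eta\in C^1([0,\infty))$ satisfies
\[
E:=2z\eta'+\eta(\eta-b_\ell)+2zV_\ell<0\quad\text{on }(0,\infty).
\]
Then $\mathcal K_\ell$ has no eigenfunction in $C^\infty([0,\infty))\cap L^2(\rho\,dz)$ with $\re\lambda\ge0$, and $\dim X_H\le1$.
\end{lemma}

\begin{proof}
We have $\mathcal K_\ell\kappa=\rho^{-1}(2z\rho\kappa')'+(b_\ell'+V_\ell)\kappa$. For $\psi\in C_c^\infty([0,\infty))$, an integration by parts gives
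\[
\mathcal Q(\psi):=\int_0^\infty\Big(2z|\psi'|^2-(b_\ell'+V_\ell)|\psi|^2\Big)\rho
=\int_0^\infty\Big(2z\Big|\psi'+\frac{b_\ell-\eta}{2z}\psi\Big|^2-\frac E{2z}|\psi|^2\Big)\rho .
\]
Let $\mathcal K_\ell\kappa=\lambda\kappa$ with $\kappa$ and $\lambda$ as in the statement. Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is a cut-off equal to $1$ near $0$. Testing the equation against $\chi_R^2\bar\kappa\rho$ gives
\[
\mathcal Q(\chi_R\kappa)=-\re\lambda\int\chi_R^2|\kappa|^2\rho+\int2z(\chi_R')^2|\kappa|^2\rho\le\frac CR .
\]
Letting $R\to\infty$ and using $E<0$, we get $\kappa=0$.

For $f\in X_H$, the function $h'$ grows at most polynomially, because $f$ is bounded and $2zg'=F-mg$. So the image of $X_H$ under $f\mapsto h'$ is a finite dimensional $\mathcal K_\ell$-invariant subspace of $L^2(\rho\,dz)$, on which all eigenvalues have $\re\lambda\ge0$. This image must be $\{0\}$, so $h$ is constant.
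\end{proof}

Suppose now that $\ell\ge2$, so that $m\geq 7$, and set $\theta=\gamma^{-1}I_m\gamma>0$. The identity $D_m\gamma=2(\ell-1)\gamma-U'$ gives
\begin{equation}\label{sign}
1-2(\ell-1)\theta=\gamma^{-1}I_m(-U')>0 .
\end{equation}
The product rule gives $D_m(GI_m\gamma)=\gamma G-2z\theta\gamma^2h$, that is,
\begin{equation}\label{split}
I_m(\gamma G)=\theta\gamma G+2I_m(z\theta\gamma^2h).
\end{equation}
Consequently $M_\ell=M_\ell^-$, where
\begin{equation}\label{Mpm}
M_\ell^\pm h=2zh''+b_\ell h'+V_\ell h+\ell\big(1-2(\ell-1)\theta\big)\int_z^\infty\gamma h\ \pm\ \frac{4\ell(\ell-1)}\gamma I_m(z\theta\gamma^2h).
\end{equation}
Both integral terms of $M_\ell^+$ have nonnegative kernels. For $h=1$ we have $G=w$, and \eqref{split} yields
\begin{equation}\label{M1}
M_\ell^+1=1-\frac\ell2-\frac{2(\ell-1)}\gamma\Big\{\gamma J+\ell\,I_m\big[(w-4z\theta\gamma)\gamma\big]\Big\}.
\end{equation}

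\begin{lemma}[Maximum principle]\label{high}
Let $\ell\ge2$. Assume that $\psi=(1+z)^\delta$ satisfies $M_\ell^+\psi<0$ on $[0,\infty)$, for some $\delta\in[0,\frac12)$. Then $X_H=\{0\}$.
\end{lemma}

\begin{proof}
\step{1}{A growing supersolution.}
Let $\psi_1=(1+z)^{1/2}$. Since $\theta$ is bounded by \eqref{sign} and $m>6$, both integral terms of $M_\ell^+\psi_1$ are $O(\psi_1/z)$ at infinity. Hence
\[
M_\ell^+\psi_1=\Big(\frac{1-\ell}2+O(z^{-1})\Big)\psi_1
\]
is negative outside a compact interval. For small $\varepsilon>0$, the function $\hat h=\psi+\varepsilon\psi_1$ thus satisfies $M_\ell^+\hat h<0$ on $[0,\infty)$.

\step{2}{Comparison.}
If $X_H\ne\{0\}$, it contains an eigenfunction. So $M_\ell^-h=\lambda h$ with $h\not\equiv0$ and $\re\lambda\ge0$. By \eqref{decayg}, $h=O(z^\beta)=o(\hat h)$ at infinity. Therefore $|h|/\hat h$ attains its maximum at some $z_0\ge0$. After multiplying $h$ by a complex number, we have $|h|\le\hat h$ everywhere and $h(z_0)=\hat h(z_0)$.

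The function $\zeta=\hat h-\re h\geq 0$ vanishes at $z_0$, so $2z\zeta''+b_\ell\zeta'+V_\ell\zeta\ge0$ at $z_0$. This includes the case $z_0=0$, because $b_\ell(0)=m+2>0$. Using $|h|\le\hat h$ and \eqref{sign} in the integral terms of \eqref{Mpm}, we find
\[
0\le(\re\lambda)\,\hat h(z_0)=\re(M_\ell^-h)(z_0)\le(M_\ell^+\hat h)(z_0)<0,
\]
a contradiction.
\end{proof}

\subsection{The explicit profile}

\begin{proposition}\label{modeU0}
For $U=U_0$ and every $d\ge3$, we have $X_u=\Span(\Lambda U_0,\partial_1U_0,\dots,\partial_dU_0)$. Moreover, $N_0=1$ in the sense of \cite{CZ}.
\end{proposition}

\begin{proof}
Let $c=d-2$ and $\tau=z/(z+c)\in[0,1)$. Then
\[
U_0=\frac{2c(z+d)}{(z+c)^2},\qquad w=\frac2{z+c},\qquad\gamma=\frac{w^2}2,\qquad z\gamma=\tau w,\qquad J=0,\qquad b_\ell=m+2-z-4\tau .
\]
In particular $U_0$ is admissible.

\step{1}{Degrees $0$ and $1$.}
We take $\eta=b_\ell$ in Lemma \ref{low}. Since $b_\ell'=-1-cw^2$,
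\[
E=2z(b_\ell'+V_\ell)=-2z\Big(\frac\ell2+\ell w+cw^2\Big)<0 .
\]
So $X_H$ is spanned by $\Lambda U_0$ if $\ell=0$, and by $\nabla H\cdot\nabla U_0$ if $\ell=1$.

The number $N_0$ counts the nonnegative eigenvalues of $B_0$, viewed as a self-adjoint operator in $L^2(z^{d/2}(z+c)^2e^{-z/2}dz)$. An eigenfunction $g$ is smooth, and both $g$ and $\sqrt zg'$ lie in this space. Here $\rho=z^{d/2+1}(z+c)^{-2}e^{-z/2}$, so $\kappa=(g/\gamma)'=(g'+wg)/\gamma$ belongs to $L^2(\rho\,dz)$. If the eigenvalue is nonnegative, \eqref{K} and Lemma \ref{low} give $\kappa=0$. Since $B_0\gamma=\gamma$, this proves $N_0=1$.

\step{2}{Degrees $\ell\ge2$ with $m\ge8$.}
For $0<\sigma\le1$, the weighted arithmetic-geometric mean inequality gives $(\sigma z+c)/(z+c)=1-\tau+\tau\sigma\ge\sigma^\tau$. Hence
\begin{equation}\label{amgm}
I_m\big[(z+c)^{-a}\big]\le\frac{(z+c)^{-a}}{m-2a\tau}\qquad\text{for }0\le2a<m .
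\end{equation}
The function $\theta=\frac12\int_0^1\sigma^{m/2-1}(1-\tau+\tau\sigma)^{-2}d\sigma$ is nondecreasing in $z$, and
\begin{equation}\label{theta}
\frac1m\le\theta\le\frac1{m-4}.
\end{equation}
If $m\ge8$, then $w-4z\theta\gamma=(1-4\tau\theta)w>0$. By \eqref{M1}, $M_\ell^+1<0$, and Lemma \ref{high} gives $X_H=\{0\}$.

\step{3}{The remaining case $d=3$, $\ell=2$.}
Now $m=7$ and $c=1$. Let $\psi=(1+z)^\delta$, so that $z\theta\gamma^2\psi=4\tau\theta(1+z)^{\delta-3}$. Since $\tau\theta$ is nondecreasing, \eqref{Mpm} and \eqref{amgm} give
\[
(1+z)\frac{M_2^+\psi}\psi\le2\delta(\delta-1)\tau+\delta(9-z-4\tau)-4+\frac{4(1-2\theta)}{1-\delta}+\frac{16\tau\theta}{7-(6-2\delta)\tau}.
\]
We choose $\delta=\frac1{12}$. As $\tau/(6-5\tau)=z/(6+z)$ and $9+\frac{48}{11}<\frac{27}2$, we obtain
\[
12(1+z)\frac{M_2^+\psi}\psi\le R_k(z):=\frac{27}2-z-\frac{35z}{6(1+z)}-k\,\frac{42-4z}{6+z},\qquad k=\frac{1152}{77}\theta .
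\]
By \eqref{theta}, $2\le k\le5$. Since $R_k$ is affine in $k$, it suffices to show that $R_2$ and $R_5$ are negative. We compute
\begin{align*}
-6(1+z)(6+z)R_2&=z(6z^2-52z+135)+18,\\
-6(1+z)(6+z)R_5&=z(6z^2-124z+819)+774 .
\end{align*}
The two quadratic factors have discriminants $-536$ and $-4280$, so both expressions are positive for $z\ge0$. Lemma \ref{high} again gives $X_H=\{0\}$.
\end{proof}

\begin{remark}\label{margin}
For $U_0$, \eqref{M} and \eqref{amgm} give $0>M_21=-4\gamma^{-1}I_{d+4}(w\gamma)\ge-8(d-2)^{-2}$ on $[0,\infty)$. So $h=1$ is an approximate zero mode of degree two when $d$ is large.
\end{remark}

\subsection{Concentrated profiles}

Let $4\le d\le9$. The core of a concentrated profile is described by the smooth solution $W$ of the stationary equation
\begin{equation}\label{eqW}
2zW''+(d+2+2zW)W'+dW^2=0,\qquad W(0)=1/d .
\end{equation}
For a positive solution of \eqref{eqw}, set $\alpha=zw$ and $\nu=-zw'/w$. Let a dot denote $z\,d/dz$. Then
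\begin{equation}\label{system}
\dot\alpha=\alpha(1-\nu),\qquad\dot\nu=\Big(\frac d2-\nu\Big)(\alpha-\nu)+\frac z2(\nu-1).
\end{equation}
The constant solution $(1,1)$ corresponds to $w=1/z$. The function
\[
\mathcal E=\alpha-1-\log\alpha+\int_1^\nu\frac{s-1}{d/2-s}\,ds
\]
has a strict minimum at $(1,1)$ and satisfies
\begin{equation}\label{lyap}
\dot{\mathcal E}=-(\nu-1)^2\Big(1-\frac z{d-2\nu}\Big).
\end{equation}
For $W$, \eqref{system} and \eqref{lyap} hold with the explicit factor $z$ replaced by $0$.

\begin{lemma}\label{steady}
The function $W$ is global and positive, and $W'<0$, $(D_dW)'<0$. Its trajectory $(\alpha,\nu)$ tends to $(1,1)$, and $\nu_0:=\sup\nu<\frac32$. Moreover,
\begin{equation}\label{magic}
W''+WW'=(d-2)\,I_{d+4}(-WW').
\end{equation}
\end{lemma}

\begin{proof}
The function $Q=D_dW$ solves $Q'=-WQ$ with $Q(0)=1$. So $Q>0$, $W=I_dQ>0$, $Q'<0$ and $W'=I_{d+2}Q'<0$. In particular the solution is global.

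Let $P=W''+WW'$. Then \eqref{eqW} reads $2zP+(d+2)W'+dW^2=0$. Differentiating gives $D_{d+4}P=-(d-2)WW'$, which is \eqref{magic}. Hence $P>0$, that is, $d\alpha<(d+2)\nu$ for $z>0$. Also $\nu<d/2$, because $Q>0$.

Since $\dot{\mathcal E}=-(\nu-1)^2$, the trajectory stays in a compact subset of $(0,\infty)\times(0,d/2)$ for $z\ge1$. It tends to $(1,1)$ by LaSalle's principle. If $\sup\alpha>1$, this supremum is attained at a point where $\nu=1$. So in any case $\sup\alpha<(d+2)/d\le\frac32$. If $\nu_0>1$, it is attained at a point where $\nu=\alpha$. Hence $\nu_0<\frac32$.
\end{proof}

\begin{lemma}\label{convergence}
Let $U^{(k)}$ be radial profiles with $U^{(k)}(0)=1/\mu_k\to+\infty$. Assume that each is nonincreasing or satisfies $|y|^2|U^{(k)}|\le M$ for $|y|\ge1$. Let $w_k=I_dU^{(k)}$. Then:

\noindent{\rm(i)} $\mu_kw_k(\mu_k\,\cdot)\to W$ in $C^2_{\rm loc}([0,\infty))$.

\noindent{\rm(ii)} If $z_k/\mu_k\to\infty$, then $(zw_k,\,z^2w_k',\,z^3w_k'')(z_k)\to(1,-1,2)$.
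\end{lemma}

\begin{proof}
\step{1}{The core.}
The function $W_k=\mu_kw_k(\mu_k\,\cdot)$ solves \eqref{eqW} with right-hand side $\mu_k(zW_k'+W_k)$. So (i) is the continuous dependence of the regular solution on the parameter $\mu_k$.

\step{2}{Bounded $z$.}
By \eqref{lyap}, small sublevel sets of $\mathcal E$ around $(1,1)$ are forward invariant as long as $z\le1$. Fix one of them. By (i) and Lemma \ref{steady}, there is an $R$ such that $(\alpha_k,\nu_k)(R\mu_k)$ lies in this set for all large $k$. The trajectory then stays in it on $[R\mu_k,1]$. In particular $(\alpha_k,\nu_k)(1)\to(1,1)$. By continuous dependence in \eqref{system}, this convergence is uniform on $[1,Z]$ for each $Z$. Using \eqref{eqw} for the second derivative, we get (ii) for bounded sequences $z_k$.

\step{3}{The tail.}
There is a fixed $Z\ge10d$ such that $|U^{(k)}|\le\frac15$ and $d|w_k|\le\frac15$ on $[Z,\infty)$, for all large $k$. For nonincreasing profiles this follows from Step 2 at $z=Z$. Otherwise it follows from the bound $2z|U^{(k)}|\le M$, the identity $(z^{d/2}w_k)'=\frac12z^{d/2-1}U^{(k)}$ and $w_k(1)\to1$.

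We drop the index $k$. By \eqref{eqw} and \eqref{eqgamma}, $\phi=(zw)'$ solves
\[
2z\phi''+(d+2-z+2zw)\phi'+(U+dw-2)\phi=0,
\]
and $\phi\to0$ at infinity. On $[Z,\infty)$ the zeroth order coefficient is negative. The same operator maps $z^{-3/2}$ to
\[
\Big(-\frac{3(d-3)}{2z}-\frac12+U+(d-3)w\Big)z^{-3/2}<0 .
\]
The maximum principle gives $|\phi(z)|\le|\phi(Z)|(Z/z)^{3/2}$.

Next, let $2z\varrho'=(d+2-z+2zw)\varrho$ with $\varrho>0$. On $[Z,\infty)$ we have $\varrho'\le-\varrho/4$ and $|(\varrho\phi')'|\le2\varrho|\phi|/z$. By \eqref{eqw}, $\phi'$ grows at most polynomially. Integrating from infinity gives $|\phi'(z)|\le8|\phi(Z)|Z^{3/2}z^{-5/2}$.

By Step 2, $\phi(Z)\to0$ and $Zw(Z)\to1$ as $k\to\infty$. So $zw\to1$, $z\phi\to0$ and $z^2\phi'\to0$ uniformly on $[Z,\infty)$. This completes the proof of (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
It suffices to prove the conclusion for large $k$ along any sequence as in Lemma \ref{convergence}. We again drop the index.

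\step{1}{Uniform bounds.}
Fix $\nu_1\in(\nu_0,\frac32)$ and set $a=\frac{4\nu_1}{3-\nu_1}-2$. Since $\nu_1>1$, we have $0<a<2$. We claim that for large $k$, on all of $[0,\infty)$,
\begin{equation}\label{uniform}
U'<0,\qquad w>0,\qquad zw\le2,\qquad z\gamma\le\nu_1w,\qquad\gamma J>a\,I_{d+4}(w\gamma).
\end{equation}
It is enough to check each inequality along sequences $z_k$ such that $z_k/\mu_k$ has a limit in $[0,\infty]$.

If the limit is finite, we use Lemma \ref{convergence}(i) and Lemma \ref{steady}, whose proof also gives $zW<\frac32$. Since $\gamma J=w''+ww'$, \eqref{magic} shows that $\gamma J/I_{d+4}(w\gamma)$ tends to $d-2>a$.

If the limit is infinite, Lemma \ref{convergence}(ii) gives $z^2U'\to2-d$, $zw\to1$ and $z\gamma/w\to1$ at $z_k$. So the first four inequalities hold everywhere, and they imply $0<w\gamma\le6z^{-3}$. By dominated convergence,
\[
z_k^3\,I_{d+4}(w\gamma)(z_k)\to\frac12\int_0^1\sigma^{\frac d2-2}d\sigma=\frac1{d-2},\qquad\text{while}\quad z_k^3(\gamma J)(z_k)\to1 .
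\]
The ratio again tends to $d-2$, and \eqref{uniform} is proved. By \eqref{uniform} and Lemma \ref{convergence}(ii), $U$ is admissible.

\step{2}{Degrees $\ell\ge2$.}
By \eqref{uniform}, $w(\sigma z)\le\sigma^{-\nu_1}w(z)$ for $\sigma\le1$. Since $m\ge4+2\ell$,
\[
z\theta\gamma=zI_m\gamma\le\frac{\nu_1}2\int_0^1\sigma^{\frac m2-2}w(\sigma z)\,d\sigma\le\frac{\nu_1w}{2(\ell+1-\nu_1)} .
\]
Hence
\[
\ell(4z\theta\gamma-w)\le\Big(\frac{2\nu_1\ell}{\ell+1-\nu_1}-\ell\Big)w\le aw,
\]
because the middle factor decreases in $\ell$ and equals $a$ at $\ell=2$. On positive functions $I_m\le I_{d+4}$. So the braces in \eqref{M1} are at least $\gamma J-aI_{d+4}(w\gamma)>0$. Lemma \ref{high} gives $X_H=\{0\}$, for all $\ell\ge2$ at once.

\step{3}{Degree $1$.}
Choose $z_0\in(0,1)$ and a smooth $\chi$ with $\chi=0$ on $[0,z_0]$, $\chi=1$ on $[1,\infty)$ and $0\le z\chi'\le\frac1{2d}$. Let $b=d-2-z$. We take $\eta=\chi b/2$ in Lemma \ref{low}.

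On $(0,z_0]$ we have $E=z(1-2w)<0$, since $w\ge w(1)\to1$. On $[z_0,\infty)$, Lemma \ref{convergence}(ii) gives $zw=1+o(1)$ and $b_1=b+o(1)$ uniformly. Therefore
\begin{align*}
E&=z\chi'b+(1-\chi)z-2-\frac{\chi(2-\chi)}4b^2+o(1)(1+\chi|b|)\\
&\le-\frac12-\frac{\chi b^2}4+o(1)(1+\chi|b|),
\end{align*}
which is negative for large $k$. So $X_H$ is spanned by $\nabla H\cdot\nabla U$.
\end{proof}

\section{Dynamical control of the flow}\label{s4}

In this section $U$ is any profile and functions are real valued. Let $\Pi_u$ and $\Pi_s$ be the projections associated with $L^p=X_u\oplus X_s$.

\subsection{Analyticity of the flow}

\begin{lemma}\label{flow}
Let $0<\tau_0<1$. For $(v,\tau,\xi)$ near $(0,\tau_0,0)$ in $\cB\times\R\times\R^d$, the solution $u$ with data $U+v$ exists on $(0,\tau]$. The map $(v,\tau,\xi)\mapsto u(\tau,\cdot+\xi)\in L^p$ is real analytic, and its derivative in $v$ at $(0,\tau_0,0)$ is the linearized flow. Moreover,
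\[
\sup_{0<t\le\tau_0}t^\beta\|u(t)-u_*(t)\|_p\lesssim\|v\|_\cB .
\]
\end{lemma}

\begin{proof}
In terms of $\hat u(t,x)=u(\tau t,x+t\xi)$, $0<t\le1$, the equation becomes
\[
\hat u(t)=e^{t\tau\Delta}(U+v)+\int_0^te^{(t-t')\tau\Delta}\nabla\cdot\big(\xi\hat u-\tau\hat u\nabla\Phi_{\hat u}\big)(t')\,dt' .
\]
We solve it in the space $\mathcal Z$ of functions in $C((0,1];L^p)$ with finite norm $\sup t^\beta\|\hat u(t)\|_p$. The right-hand side is a continuous polynomial in $(v,\xi,\hat u)$ with values in $\mathcal Z$, by \eqref{bilinear} and the identity $\int_0^t(t-t')^{\beta-1}t'^{-2\beta}dt'=Ct^{-\beta}$. Its coefficients are analytic in $\tau$. Indeed,
\[
e^{t\tau\Delta}=\sum_{j\geq0}\frac{(\tau-\tau_0)^j}{j!}\big[(t\Delta)^je^{t\tau_0\Delta/2}\big]e^{t\tau_0\Delta/2},
\]
and the operator in brackets has norm at most $C^jj!$ on $L^p$, uniformly in $t$.

At $(0,\tau_0,0)$ the solution is $u_*(\tau_0t)$, which is bounded in $L^p$. There, the derivative of the right-hand side in $\hat u$ is a Volterra operator with kernel $O((t-t')^{\beta-1})$. It is a contraction for the equivalent norm $\sup e^{-At}t^\beta\|\cdot\|_p$ if $A$ is large. The analytic implicit function theorem thus applies. By uniqueness, the resulting $u$ does not depend on $(\tau,\xi)$.
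\end{proof}

\subsection{Renormalisation and the stable manifold}

For small $f\in L^p$, let $u$ be the solution with data $U+f$, and set
\[
\mathcal R(f)=\tfrac14u\big(\tfrac34,\tfrac\cdot2\big)-U .
\]
By Lemma \ref{flow}, $\mathcal R$ is analytic near $0$ in $L^p$. It satisfies $\mathcal R(0)=0$ and $D\mathcal R(0)=S:=S(\log4)$.

\begin{lemma}\label{manifold}
There is an analytic map $\Gamma$ from a neighbourhood of $0$ in $L^p$ to $X_u$, with $\Gamma(0)=0$ and $D\Gamma(0)=\Pi_u$, such that $\Gamma(f)=0$ implies
\[
\|\mathcal R^k(f)\|_p\lesssim4^{-\omega k}\|f\|_p\qquad\text{for all }k\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal N=\mathcal R-S$. Let $\mathcal Y$ be the space of sequences $(f_k)_{k\ge0}$ in $L^p$ with finite norm $\sup4^{\omega k}\|f_k\|_p$. For $a\in X_s$, consider in $\mathcal Y$ the equation
\begin{equation}\label{LP}
f_k=S^ka+\sum_{0\le j<k}S^{k-1-j}\Pi_s\mathcal N(f_j)-\sum_{j\ge k}S^{k-1-j}\Pi_u\mathcal N(f_j).
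\end{equation}
We have $\|S^k\Pi_s\|\lesssim4^{-2\omega k}$, and $\|S^{-k}\Pi_u\|$ grows at most polynomially. So both sums define bounded linear operators on $\mathcal Y$, applied to $(\mathcal N(f_j))_j$. Applying the power series of $\mathcal N$ termwise shows that $(f_j)\mapsto(\mathcal N(f_j))$ is analytic near $0$ in $\mathcal Y$, with zero derivative at $0$.

The implicit function theorem gives a solution of \eqref{LP}, analytic in $a$ and of norm $O(\|a\|_p)$. It satisfies $f_{k+1}=\mathcal R(f_k)$ and $f_0=a+\vartheta(a)$, where $\vartheta(a)\in X_u$ is $O(\|a\|_p^2)$. We set $\Gamma(f)=\Pi_uf-\vartheta(\Pi_sf)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
By Proposition \ref{modeU0}, $N=d+1$ for $U_0$. So Theorem \ref{th1} is a special case of Theorem \ref{th2}, which we now prove.

\step{1}{Choice of the parameters.}
Since $C_c^\infty$ is dense in $L^p$, we have $\Pi_u(C_c^\infty)=X_u$. Choose $\varphi_j\in C_c^\infty$ such that the $\Pi_u\varphi_j$ complete $\Lambda U,\partial_1U,\dots,\partial_dU$ to a basis of $X_u$. For the solution $u$ with data $U+v$, set
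\[
\mathcal F(v,T,\xi)=\tfrac14u\big(T-\tfrac14,\,\xi+\tfrac\cdot2\big)-U .
\]
By Lemma \ref{flow}, $\mathcal F$ is analytic near $(0,1,0)$, where it vanishes. Consider the equation
\[
\Gamma\Big(\mathcal F\Big(v_0+\sum_jc_j\varphi_j,\,T,\,\xi\Big)\Big)=0 .
\]
Its derivative in $(c,T,\xi)$ at $v_0=0$, $(c,T,\xi)=(0,1,0)$ is
\[
(\dot c,\dot T,\dot\xi)\mapsto\sum_j\dot c_jS\Pi_u\varphi_j+2\dot T\Lambda U+2\dot\xi\cdot\nabla U .
\]
This is an isomorphism onto $X_u$, because $S$ is invertible on $X_u$ and preserves the span of the symmetry modes. The implicit function theorem gives analytic functions $c(v_0)$, $T(v_0)$ and $\xi=x_*(v_0)$. This will prove (iii) once $T$ and $x_*$ are identified as the blow-up time and point.

By local uniqueness, $c(v_0+\sum a_j\varphi_j)=c(v_0)-a$ for small $a$. So $c$ is a submersion, and near $U$ the data in Theorem \ref{th2} form the manifold $U+\{c=0\}$.

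\step{2}{Global norms of the remainder.}
Let $\varepsilon=\|v_0\|_\cB$ and let $f_0$ be the value of $\mathcal F$ at the parameters just chosen. Then $\|f_0\|_p\lesssim\varepsilon$ and $\Gamma(f_0)=0$. By Lemma \ref{manifold}, $f_k=\mathcal R^k(f_0)$ satisfies $\|f_k\|_p\lesssim4^{-\omega k}\varepsilon$. For $0<r\leq\frac12$ define
\[
u_r(t,x)=r^2u(T-r^2+r^2t,\,x_*+rx),\qquad0\le t<1 .
\]
By induction and scaling, $u$ exists up to time $T$, and $u_r(0)=U+f_k$ for $r=2^{-k-1}$. For this $r$, Lemmas \ref{flow} and \ref{smoothing} bound $u_r-u_*$ in $L^p\cap L^\infty$ by $C\|f_k\|_p$, for $\frac34\le t\le\frac{15}{16}$. In the original variables these intervals cover $[T-\frac1{16},T)$. On that interval we therefore have
\begin{equation}\label{global}
\|\tilde u\|_p\lesssim\varepsilon(T-t)^{\omega-\beta},\qquad\|\tilde u\|_\infty\lesssim\varepsilon(T-t)^{\omega-1},\qquad\|\nabla\Phi_{\tilde u}\|_\infty\lesssim\varepsilon(T-t)^{\omega-\frac12}.
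\end{equation}
The last bound follows from $\|\nabla\Phi_f\|_\infty\lesssim R\|f\|_\infty+R^{1-d/p}\|f\|_p$ with $R=\sqrt{T-t}$. In particular $u$ blows up at time $T$ and at the point $x_*$, with the type I rate.

\step{3}{The pointwise bound.}
Let $0<r\le\frac14$. The function $v=u_r-u_*$ solves
\[
\partial_tv=\Delta v-\nabla\cdot\big(v\nabla\Phi_{u_r}+u_*\nabla\Phi_v\big).
\]
Recall that $u_*$ and $\nabla\Phi_{u_*}$ are bounded on $\{|x|\ge\frac12\}$. By \eqref{global}, Lemma \ref{local} applies with $q=\infty$, $a=1$, $\delta=C\varepsilon r^{2\omega}$ and a constant $C_0$ independent of $r$. It gives
\[
|\tilde u(t,x)|\lesssim\varepsilon r^{2\omega-2}\qquad\text{for }|x-x_*|\ge r,\quad T-r^2\le t<T .
\]
Take $r=\min(|x-x_*|,\frac14)$, and use \eqref{global} instead when $T-t>r^2$. This proves (i), and shows that $x_*$ is the only blow-up point.

\step{4}{Convergence of the solution.}
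We apply Lemma \ref{local} to $u_r$ itself, with $q=\infty$, $b=\nabla\Phi_{u_r}$ and $f=0$. It shows that $u(t)$ converges uniformly on $\{|x-x_*|\ge r\}$, for every $r\le\frac14$.

Now let $u_0\in L^q\cap L^\infty$ with $1\le q<d/2$. Then $u$ and $\nabla\Phi_u$ are bounded on compact subintervals of $[0,T)$. The standard $L^q$ estimate for \eqref{KS} and the type I rate give
\[
\|u(t)\|_q\le\|u_0\|_q\exp\int_0^t\|u\|_\infty\le C(u_0)(T-t)^{-a}
\]
for some $a$. So Lemma \ref{local} also applies with this $q$, and $u(t)$ converges in $L^q(\{|x-x_*|\ge\frac14\})$. On the remaining ball, (i) gives $|u|\lesssim|x-x_*|^{-2}\in L^q$, and dominated convergence completes the proof of (ii).
\end{proof}

\appendix
\section{Two parabolic estimates}

\begin{lemma}\label{smoothing}
Let $0\le t_0<t_1<t_2<1$. Let $u,v\in C([t_0,t_2];L^p)$ with $\|u\|_p\le C_0$, and assume that $v$ is a mild solution of
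\[
\partial_tv=\Delta v-\nabla\cdot(v\nabla\Phi_u+u_*\nabla\Phi_v).
\]
Then $\sup_{[t_1,t_2]}\|v\|_\infty\le C\sup_{[t_0,t_2]}\|v\|_p$, where $C$ depends only on $C_0$, the $t_i$, $d$, $p$ and $U$.
\end{lemma}

The case $u=u_*$ is the linearized equation. The case $u=u_*+v$ is the equation for the difference of two solutions.

\begin{proof}
Let $p\le q\le q_1\le\infty$ with $1/q-1/q_1\le\beta/d$. Since $u_*$ is bounded in $L^p\cap L^\infty$ on $[0,t_2]$, H\"older's inequality and the heat kernel bounds give, for $0<t\leq 1$,
\[
\|e^{t\Delta}\nabla\cdot(v\nabla\Phi_u+u_*\nabla\Phi_v)\|_{q_1}\le Ct^{\frac\beta2-1}\big(\|v\|_q+\|v\|_p\big).
\]
By Duhamel's formula, a bound in $L^p\cap L^q$ on a time interval yields a bound in $L^{q_1}$ after any fixed delay. Finitely many such steps lead from $q=p$ to $q_1=\infty$.
\end{proof}

\begin{lemma}\label{local}
Let $1\le q\le\infty$, $a\ge0$, $0<\omega<\frac12$ and $\Omega=\{|x|\ge\frac12\}$. Let $v$ be a smooth solution of $\partial_tv=\Delta v-\nabla\cdot(vb+f)$ on $[0,1)\times\R^d$ such that
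\[
\|b\|_{L^\infty(\Omega)}\le C_0(1-t)^{\omega-\frac12},\qquad\|f\|_{L^q(\Omega)}\le\delta(1-t)^{\omega-\frac12},\qquad\|v\|_{L^q(\Omega)}\le\delta(1-t)^{-a}.
\]
Then $\|v(t)\|_{L^q(|x|\ge1)}\le C(C_0,a,\omega,d)\,\delta$, and $v(t)$ converges in $L^q(|x|\ge1)$ as $t\to1$.
\end{lemma}

\begin{proof}
Let $\frac12\le r_1<r_2\le1$. Let $\chi$ be smooth, equal to $0$ for $|x|\le r_1$ and to $1$ for $|x|\ge r_2$. Then
\[
(\partial_t-\Delta)(\chi v)=-\nabla\cdot\big(2v\nabla\chi+\chi(vb+f)\big)+v\Delta\chi+\nabla\chi\cdot(vb+f).
\]
If $\|v\|_{L^q(|x|\ge r_1)}\lesssim\delta(1-t)^{-a}$, Duhamel's formula gives
\[
\|\chi v(t)\|_q\lesssim\delta+\delta\int_0^t(t-t')^{-\frac12}(1-t')^{\omega-\frac12-a}dt'\lesssim\delta(1-t)^{-\max(a-\frac\omega2,0)}.
\]
After finitely many steps with increasing radii, the bound holds with $a=0$ on $\{|x|\ge\frac34\}$.

We apply Duhamel's formula once more, with $r_1=\frac34$ and $r_2=1$. The times $t'>1-\sigma$ contribute $O(\sigma^\omega)$ in $L^q$, uniformly in $t$. For fixed $\sigma>0$, the remaining terms converge in $L^q$ as $t\to1$. Hence $\chi v(t)$ converges in $L^q$.
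\end{proof}

\begin{thebibliography}{99}

\bibitem{Ang} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem{BDP} A. Blanchet, J. Dolbeault, B. Perthame, \emph{Two-dimensional Keller--Segel model: optimal critical mass and qualitative properties of the solutions}, Electron. J. Differential Equations (2006), No. 44.

\bibitem{BCKSV} M. P. Brenner, P. Constantin, L. P. Kadanoff, A. Schenkel, S. C. Venkataramani, \emph{Diffusion, attraction and collapse}, Nonlinearity 12 (1999).

\bibitem{CS} L. D. Chabi, P. Souplet, \emph{Sharp macroscopic blow-up behavior for the parabolic-elliptic Keller--Segel system in dimensions $n\ge3$}, arXiv:2601.14469.

\bibitem{CGMN1} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, \emph{Refined description and stability for singular solutions of the 2D Keller--Segel system}, Comm. Pure Appl. Math. 75 (2022).

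\bibitem{CGMN2} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, \emph{Collapsing-ring blowup solutions for the Keller--Segel system in three dimensions and higher}, J. Funct. Anal. 285 (2023).

\bibitem{CZ} C. Collot, K. Zhang, \emph{On the stability of Type I self-similar blowups for the Keller--Segel system in three dimensions and higher}, arXiv:2406.11358.

\bibitem{EN} K.-J. Engel, R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.

\bibitem{GMS} Y. Giga, N. Mizoguchi, T. Senba, \emph{Asymptotic behavior of type I blowup solutions to a parabolic-elliptic system of drift-diffusion type}, Arch. Ration. Mech. Anal. 201 (2011).

\bibitem{GS} I. Glogi\'c, B. Sch\"orkhuber, \emph{Stable singularity formation for the Keller--Segel system in three dimensions}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2209.11206.

\bibitem{HMV} M. A. Herrero, E. Medina, J. J. L. Vel\'azquez, \emph{Self-similar blow-up for a reaction-diffusion system}, J. Comput. Appl. Math. 97 (1998).

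\bibitem{Irwin} M. C. Irwin, \emph{On the stable manifold theorem}, Bull. London Math. Soc. 2 (1970).

\bibitem{Kato} T. Kato, \emph{Strong $L^p$-solutions of the Navier--Stokes equation in $\R^m$, with applications to weak solutions}, Math. Z. 187 (1984).

\bibitem{LSZ} T. Li, Y. Sun, K. Zhang, \emph{Nonradial stability of an infinite family of self-similar blow-up profiles for the three-dimensional Keller--Segel equation}, arXiv:2609.06479.

\bibitem{LWZ} T. Li, D. Wei, Z. Zhang, \emph{Pseudospectral and spectral bounds for the Oseen vortices operator}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{LZ1} Z. Li, T. Zhou, \emph{Finite-time blowup for Keller--Segel--Navier--Stokes system in three dimensions}, arXiv preprint, 2024.

\bibitem{LZ2} Z. Li, T. Zhou, \emph{Nonradial stability of self-similar blowup to Keller--Segel equation in three dimensions}, arXiv:2501.07073.

\bibitem{NNZ} V. T. Nguyen, N. Nouaili, H. Zaag, \emph{Construction of type I-Log blowup for the Keller--Segel system in dimensions 3 and 4}, arXiv preprint, 2023.

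\bibitem{NWZ} V. T. Nguyen, Z.-A. Wang, K. Zhang, \emph{Infinitely many self-similar blow-up profiles for the Keller--Segel system in dimensions 3 to 9}, J. Differential Equations 458 (2026), 114033.

\bibitem{RS} P. Rapha\"el, R. Schweyer, \emph{On the stability of critical chemotactic aggregation}, Math. Ann. 359 (2014).

\end{thebibliography}

\end{document}
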